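\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[Energy bound for points on spheres]{Sharp additive energy bound for points on high dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension $n$, each finite subset $X$ of a sphere in $\R^n$ satisfies
\[
E(X)=\#\{(a,b,c,d)\in X^4:a+b=c+d\}\le 64\,(\#X)^{3-\frac{2}{n-2}}.
\]
Neither separation nor rationality is assumed. Lattice points show that the exponent is optimal. It is smaller than the exponent $3-\frac2{n-1}$ proposed by Bourgain and Demeter, which cannot be lowered for the paraboloid. We also obtain the corresponding sharp $L^p$ estimates.
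\end{abstract}

\maketitle

\section{Introduction}

The additive energy $E(X)$ of a finite set $X\subset\R^n$ is the number of solutions of $a+b=c+d$ in $X$. Put $e(t)=e^{2\pi it}$. For an exponential sum $f(x)=\sum_{\xi\in X}a_\xi e(\xi\cdot x)$, let
\[
\|f\|_p^p=\lim_{R\to\infty}\frac1{(2R)^n}\int_{[-R,R]^n}|f|^p .
\]
When all the coefficients equal $1$, we have $E(X)=\|f\|_4^4$.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ such that, for every $n\ge n_0$ and every finite $X\subset S^{n-1}$,
\begin{equation}\label{main-esti}
E(X)\le64\,(\#X)^{3-\frac2{n-2}}.
\end{equation}
\end{theorem}

For each cardinality, \eqref{main-esti} is sharp up to a factor depending only on $n$; see Section \ref{examples}. By affine invariance it holds on every ellipsoid.

Bourgain and Demeter \cite[Section 2.4]{BD} asked how large the energy of a finite subset of a sphere can be. Their question for $S^2$ was settled by Jing and Wu \cite{JW}, who proved $E(X)\ll_\e(\#X)^{2+\e}$. For $n\ge4$, Bourgain and Demeter proposed the bound
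\begin{equation}\label{BD-conj}
E(X)\ll_{n,\e}(\#X)^{3-\frac2{n-1}+\e}
\end{equation}
for both the sphere and the paraboloid. Theorem \ref{main} solves the problem for the sphere in all large dimensions, and the answer is a power smaller than \eqref{BD-conj}. The exponent in \eqref{main-esti} is the one that the circle method gives for integer points. The theorem says that it governs all real configurations as well.

The same holds for other moments and for arbitrary coefficients.

\begin{theorem}\label{Lp}
There is an absolute constant $C_0$ with the following property. Let $p>2$ and $n\ge C_0\max\{1,(p-2)^{-2}\}$. For every finite $X\subset S^{n-1}$ and all $a_\xi\in\mathbb C$,
\begin{equation}\label{Lp-esti}
\Big\|\sum_{\xi\in X}a_\xi e(\xi\cdot x)\Big\|_p\ll_p(\#X)^{\frac12-\frac{n}{(n-2)p}}\,\|a\|_{\ell^2}.
\end{equation}
\end{theorem}

In this range of $p$, \eqref{Lp-esti} is a form of Bourgain's conjecture on toral eigenfunctions \cite{Bo} that involves no lattice. It applies uniformly to all flat tori, with the number of frequencies in place of the $(n-2)$-th power of the radius.

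By Cauchy--Schwarz, Theorem \ref{main} also gives the sharp sumset estimate
\[
\#(X+X)\gg(\#X)^{\frac n{n-2}}.
\]
Hence, for $n\ge n_0$, a finite set $B\subset\R^n$ with $\#(B+B)\le K\#B$ has $O(K(\#B)^{1-2/n})$ points on any sphere, and spans $O(K(\#B)^{2-2/n})$ unit distances. A scaled grid attains these powers of $\#B$.

\medskip

Earlier results either stop at \eqref{BD-conj} or concern integer points. Decoupling gives \eqref{BD-conj} for well separated sets \cite{BD}. The partitioning recursion of \cite{JW} has been extended to varieties of higher dimension by Hu \cite{Hu}, and on a convex hypersurface it leads to the same exponent. A related recursion handles the threefold energy of convex curves \cite{CDW}. For subsets of $\{\xi\in\Z^4:|\xi|^2=m\}$, Mudgal \cite{Mu} obtained an exponent slightly below $7/3$, with a factor $m^\e$. For the standard torus, Bourgain's conjectured bound in terms of the radius is proved in \cite{BD} for $p\ge\frac{2(n-1)}{n-3}$, and without $\e$-loss by Pezzi \cite{Pe} for $p>\frac{2n}{n-4}$. As far as we know, no exponent below that of \eqref{BD-conj} was available for arbitrary subsets of a sphere in any dimension.

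Our constant $n_0$ is effective but very large. We do not settle the dimensions $4\le n<n_0$, and Theorem \ref{Lp} does not reach the critical exponent $p=\frac{2n}{n-2}$.

\subsection{Examples}\label{examples}
In these examples the implicit constants depend on $n$, and $[R]=\{1,\dots,R\}$.

\medskip

{\bf 1. Integer points.} The function $|\xi|^2$ takes at most $nR^2$ values on $[R]^n$. Given $N$, we can therefore find $R\asymp N^{1/(n-2)}$ and a set $X\subset[R]^n$ of $N$ points on one sphere. Then
\[
\#(X+X)\ll R^n\ \Longrightarrow\ E(X)\gg N^{3-\frac2{n-2}}.
\]
The sum $\sum_{\xi\in X}e(\xi\cdot x)$ has size $\gg N$ on a set of density $\gg R^{-n}$, so \eqref{Lp-esti} is sharp too.

\medskip

{\bf 2. Irrational points.} On $([R]+\sqrt2\,[R])^n$, the function $|\xi|^2$ takes $O(R^4)$ values. This gives $N\asymp R^{2n-4}$ points on a sphere with $\#(X+X)\ll R^{2n}$, and again $E(X)\gg N^{3-\frac2{n-2}}$.

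\medskip

{\bf 3. The paraboloid.} For
\[
X=\{(\delta\xi,\,1-\tfrac12\delta^2|\xi|^2):\xi\in[R]^{n-1}\}
\]
we have $\#(X+X)\ll R^{n+1}$, so $E(X)\gg(\#X)^{3-\frac2{n-1}}$. This set is $\delta$-separated and lies within $O(\delta^4R^4)$ of $S^{n-1}$. Thus no argument that sees only the $\delta^2$-neighborhood of the sphere can prove Theorem \ref{main}.

\subsection{Outline of the proof}
We regard $f$ as a function on the torus $\T$ dual to the group generated by $X$. The main estimate says that, if $A\subset\T$ has doubling at most $K$ in a suitable sense, then
\begin{equation}\label{outline1}
\int_A|f|^2\ll K^{C/n}|A|^{2/n}\|f\|_2^2.
\end{equation}
We apply it to a set $A$ built from the large values of $f$ by the Balog--Szemer\'edi--Gowers theorem. The polynomial losses in that theorem are affordable because $K$ is raised to the power $C/n$.

To prove \eqref{outline1}, we write the projection onto the sphere as an average of Schr\"odinger propagators $U_\theta$, as in the circle method. It then suffices to show that
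\begin{equation}\label{outline2}
|\{\theta:\|1_AU_\theta1_A\|>\eta\}|\le(K/\eta)^{C/n}|A|^{2/n}.
\end{equation}
For integer points, such a bound comes from rational approximation to $\theta$. Here we use instead the action of $\R^n$ on $\T$, and decompose the entropy $\log(1/|A|)$ over the scales of this action. There are three ingredients.
\begin{enumerate}
\item Apart from an error $O(\log K)$, the entropy comes from ranges of scales on which $A$ is concentrated in a fixed set of directions (Lemma \ref{blocks}). Their total logarithmic length is at least about $\frac1n\log(1/|A|)$.
\item There is one function $\psi$ such that $U_\theta\psi$ is nearly as concentrated as $A$ for every $\theta$ in \eqref{outline2} (Lemma \ref{weyl}).
\item A wave cannot be concentrated at scales $r$ and $r'$ at two times that differ by $2\pi rr'$ (Lemma \ref{uncertainty}).
\end{enumerate}
Each range of spatial scales therefore excludes a range of time differences of twice its logarithmic length. A packing argument gives \eqref{outline2}.

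\bigskip

\noindent{\bf Notation.} The letter $C$ denotes absolute constants that may change between occurrences. Constants implicit in $\ll$ and $O(\cdot)$ are absolute apart from the indicated subscripts. Haar measures have total mass one, and the measure of $A$ is $|A|$. The $k$-fold sumset is $kA$. We identify $1_A$ with multiplication by it, and $\|\cdot\|$ is the operator norm on $L^2$. Symmetric matrices are ordered as quadratic forms.

\section{Preliminary results}

Let $G\subset\R^n$ be a finitely generated subgroup, and let $\T=\operatorname{Hom}(G,\R/\Z)$. We write $\xi x$ for the value of $x\in\T$ at $\xi\in G$. A vector $v\in\R^n$ defines the element $\xi\mapsto\xi\cdot v$ of $\T$. This gives a meaning to $x+v$, and derivatives on $\T$ are always taken along this action. By Kronecker--Weyl equidistribution, the norm $\|f\|_p$ of the introduction is the norm in $L^p(\T)$ whenever $X\subset G$.

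Let $\Gamma\subset\R$ be the group generated by the inner products of elements of $G$, and let $\widehat\Gamma=\operatorname{Hom}(\Gamma,\R/\Z)$. In the same way, $\theta+t$ is defined for $\theta\in\widehat\Gamma$ and $t\in\R$. Define unitary operators on $L^2(\T)$ by
\[
\widehat{U_\theta g}(\xi)=e\big(\theta(|\xi|^2)\big)\,\widehat g(\xi),\qquad\xi\in G.
\]

\subsection{Combinatorial and entropy inputs}

We need the Balog--Szemer\'edi--Gowers theorem for Haar measure.

\begin{theorem}[\cite{Tao}, Theorem 5.4]\label{BSG}
Let $K\ge2$, and let $Y\subset\T$ be a nonempty open set with $\|1_Y*1_Y\|_2^2\ge|Y|^3/K$. There are an open symmetric set $H$ and a point $x_0$ such that $2H$ is covered by $K^C$ translates of $H$, and
\[
|H|\le K^C|Y|,\qquad|Y\cap(x_0+H)|\ge K^{-C}|Y|.
\]
The constant $C$ does not depend on $\T$.
\end{theorem}

Let $x$ be a random point of $\T$ with bounded density $\rho$, and put $D(x)=\int\rho\log\rho$. Suppose that $c$ is a discrete random variable with Shannon entropy $\mathbf H(c)$, and that $x$ lies in a translate of $V$ determined by $c$. Then
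\begin{equation}\label{cover}
D(x)\ge-\log|V|-\mathbf H(c).
\end{equation}
Indeed, conditioning on $c$ gives $\rho=\sum_cp_c\rho_c$. So $D(x)\ge\sum_cp_c\int\rho_c\log(p_c\rho_c)$, and Jensen's inequality applies to each term.

Let $Z$ be a standard Gaussian vector in $\R^n$, independent of $x$. For $r>0$, the density of $x+rZ$ is $\rho_r(y)=\E\rho(y-rZ)$. Differentiating the Gaussian gives $r\nabla\rho_r(y)=-\E[Z\rho(y-rZ)]$. The normalized Fisher information matrix at scale $r=e^s$ is
\[
J_x(s)=r^2\int_\T\frac{\nabla\rho_r\,\nabla\rho_r^{T}}{\rho_r}=\E[SS^T],\qquad S=\E[Z\mid x+rZ].
\]
Here and below $0/0=0$. The following facts are classical in Euclidean space \cite{St}; the last is de Bruijn's identity.

\begin{lemma}\label{fisher}
The matrix $J_x(s)$ is continuous in $s$, and $0\le J_x\le\Id$. If $x'$ is independent of $x$, then $J_{x+x'}\le J_x$. Finally,
\begin{equation}\label{debruijn}
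D(x)=\int_\R\tr J_x(s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $r^2|\nabla\rho_r|^2/\rho_r\le n\|\rho\|_\infty$, and the zero set of $\rho_r$ does not depend on $r$. Continuity follows by dominated convergence. The two upper bounds hold because conditional expectation contracts $L^2$, and
\[
\E[Z\mid x+x'+rZ]=\E[S\mid x+x'+rZ].
\]
For $\e>0$, the heat equation and integration by parts give
\[
r\frac d{dr}\int(\rho_r+\e)\log(\rho_r+\e)=-r^2\int\frac{|\nabla\rho_r|^2}{\rho_r+\e}.
\]
We have $\widehat{\rho_r}(\xi)=e^{-2\pi^2r^2|\xi|^2}\widehat\rho(\xi)$. So the uniformly bounded functions $\rho_r$ converge in $L^2$ to $\rho$ as $r\to0$, and to $1$ as $r\to\infty$. Integrate in $s$ and let $\e\to0$.
\end{proof}

\subsection{Technical lemmas}

The first lemma is an uncertainty principle. It is a variant of Carlen's identity for the Fisher information of a coherent state transform \cite{Ca}.

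\begin{lemma}\label{uncertainty}
Let $\|u\|_2=1$ and $\widehat u\in\ell^1(G)$, and let $t\ne0$ be real. Let $x$ and $x'$ have densities $|u|^2$ and $|U_tu|^2$. If $|t|=2\pi e^{s+s'}$, then
\[
J_x(s)+J_{x'}(s')\le\Id.
\]
\end{lemma}

\begin{proof}
Put $r=e^s$ and $r'=e^{s'}$. Choose $\tau=\alpha+i\beta$, with $\beta>0$, on the semicircle with endpoints $0$ and $t$, so that $\tau'=\tau-t$ satisfies $|\tau|/|\tau'|=r/r'$. Then $\tau'/\tau$ is purely imaginary and $|\tau||\tau'|=|t|\beta$. Hence
\[
r^2=\frac{|\tau|^2}{2\pi\beta},\qquad r'^2=\frac{|\tau'|^2}{2\pi\beta}.
\]
Let $\varphi(\zeta)=(4\beta)^{n/4}e(\tau|\zeta|^2)$. Thus $|\varphi|^2$ is the centered Gaussian density with covariance $(8\pi\beta)^{-1}\Id$. Fix a unit vector $v$, and define on $\T\times\R^n$
\begin{align*}
F(y,p)&=\sum_\xi\widehat u(\xi)\varphi(\xi-p)e(\xi y),\\
F_1(y,p)&=\sum_\xi\widehat u(\xi)\,\big((\xi-p)\cdot v\big)\,\varphi(\xi-p)e(\xi y).
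\end{align*}
For $h\in\R^n$ we have
\[
\varphi(\zeta+h/2)\overline{\varphi(\zeta-h/2)}=e^{-\pi\beta|h|^2}e(2\alpha\,\zeta\cdot h)|\varphi(\zeta)|^2.
\]
The integral of this in $\zeta$ is $e^{-2\pi^2r^2|h|^2}$. Inserting the factor $(\zeta+h/2)\cdot v$ multiplies the integral by $i\bar\tau(h\cdot v)/(2\beta)$. So, with $\rho=|u|^2$,
\[
\int|F|^2\,dp=\rho_r,\qquad\int F_1\overline F\,dp=\frac{\bar\tau}{4\pi\beta}\,\partial_v\rho_r .
\]
Multiply the second identity by $\omega=\tau/|\tau|$, take real parts, and apply Cauchy--Schwarz. This gives
\begin{equation}\label{one-side}
v^TJ_x(s)v\le8\pi\beta\iint\frac{(\operatorname{Re}\,\omega F_1\overline F)^2}{|F|^2}\,dp\,dy.
\end{equation}

Now define $F'$ and $F_1'$ in the same way from $U_tu$ and $\tau'$. Expanding $t|\xi-p|^2$ shows that
\[
(F,F_1)(y,p)=e(t|p|^2)\,(F',F_1')(y-2tp,p).
\]
As $\tau'/|\tau'|=\pm i\omega$, the quantity $v^TJ_{x'}(s')v$ obeys \eqref{one-side} with the imaginary part in place of the real part. The sum of the two bounds is at most $8\pi\beta\iint|F_1|^2$, which equals $1$ by Plancherel.
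\end{proof}

Next we show that convolution lowers the Fisher information by a definite amount unless it is close to a projection. The use of scores and Hermite expansions comes from the entropic central limit theorem; see \cite{JB}.

\begin{lemma}\label{sums}
Let $z_1,\dots,z_k$ be independent copies of a random point $z$ with bounded density. Let $0<b\le1$, and put $J=J_z(s)$. Then
\[
J_{z_1+\dots+z_k}(s-\log b)\le J^2+\frac{1+(k-1)b^4}{kb^2}\,(J-J^2).
\]
\end{lemma}

\begin{proof}
Let $r=e^s$. Take independent standard Gaussians $Z,Z_1',\dots,Z_k'$, independent of the $z_i$, and set
\[
Z_i=bZ+\sqrt{1-b^2}\,Z_i',\qquad y=z_1+\dots+z_k+\frac rbZ.
\]
Let $S=\E[Z\mid y]$, $S_i=\E[Z_i\mid z_i+rZ_i]$ and $R_i=S_i-JZ_i$. Since $\E[S_iZ_i^T]=J$,
\[
\E R_i=0,\qquad\E[R_iZ_i^T]=0,\qquad\E[R_iR_i^T]=J-J^2.
\]
The Gaussian $Z-bZ_i$ is independent of $(z_i,Z_i)$. It follows that $\E[R_iZ^T]=0$. It also follows that $y$ is the sum of $z_i+rZ_i$ and a point independent of $(z_i,Z_i)$. Hence $\E[S_i\mid y]=\E[Z_i\mid y]=bS$. Averaging over $i$, and using $\E[Z_i'\mid y]=0$, we get
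\begin{equation}\label{score}
bS=\E\Big[\,bJZ+\frac1k\sum_iR_i\ \Big|\ y\Big].
\end{equation}

Fix $v\in\R^n$. As a function of $Z_i$, $\E[v\cdot R_i\mid Z_i]$ has no Hermite components of degree $0$ or $1$. Conditioning on $Z$ multiplies the component of degree $l$ by $b^l$. The $R_i$ are conditionally independent and identically distributed given $Z$. So, for $i\ne j$,
\[
\E[(v\cdot R_i)(v\cdot R_j)]=\E\big[\E[v\cdot R_i\mid Z]^2\big]\le b^4\,v^T(J-J^2)v.
\]
Taking second moments in \eqref{score} proves the lemma.
\end{proof}

The next lemma is in the spirit of Hochman's inverse theorem for entropy \cite{Ho}. We need losses that are linear in $L$ and independent of $n$.

\begin{lemma}\label{blocks}
With $z$ and $z_i$ as above, suppose that $D(z_1+\dots+z_{16})\ge D(z)-L$. There are finitely many intervals $I_j=[a_j,b_j]$, with $b_{j+1}\le a_j$, and orthogonal projections $\Pi_j$ on $\R^n$ of ranks $m_j\ge1$, such that
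\begin{gather}
\tr(\Pi_jJ_z(s))\ge\tfrac58m_j\qquad(s\in I_j),\label{block1}\\
\sum_jm_j\le64L,\qquad\sum_j\min\{2m_j,n\}\,|I_j|\ge D(z)-8L.\label{block2}
\end{gather}
\end{lemma}

\begin{proof}
Write $J=J_z$ and $\Delta=\tr(J-J^2)$. Lemma \ref{sums} with $k=16$ and $b=1/2$, together with \eqref{debruijn}, gives $\int\Delta\le2L$. With $k=1$, it gives
\[
J(s+u)\le J(s)+(e^{2u}-1)\big(J(s)-J(s)^2\big)\qquad(u\ge0).
\]
In particular $\tr J(s)\le e^2\int_{s-1}^s\tr J$, so $J(s)\to0$ as $|s|\to\infty$. Applying the same inequality over finer and finer partitions, we also obtain
\begin{equation}\label{slow}
J(s')\le J(s)+2\int_s^{s'}(J-J^2)\qquad(s\le s').
\end{equation}
Let $m(s)$ be the number of eigenvalues of $J(s)$ that are at least $3/4$. This function is upper semicontinuous and has compact support. Since $\tr J\le m+4\Delta$,
\begin{equation}\label{rank}
\int m\ge D(z)-8L.
\end{equation}

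We choose the intervals from right to left, starting with $a_0=+\infty$. If $m(s)=0$ for all $s\le a_{j-1}$, stop. Otherwise let $b_j$ be the largest $s\le a_{j-1}$ with $m(s)\ge1$. Put $m_j=m(b_j)$, and let $\Pi_j$ be the corresponding spectral projection of $J(b_j)$. By \eqref{slow},
\begin{equation}\label{persist}
\tr(\Pi_jJ(s))\ge\frac34m_j-2\int_s^{b_j}\Delta\qquad(s\le b_j).
\end{equation}
Let $a_j$ be the largest $s<b_j$ such that
\[
\int_s^{b_j}\Delta\ge\frac{m_j}{16}\qquad\text{or}\qquad m(s)\ge2m_j.
\]
It exists because the left side of \eqref{persist} tends to zero as $s\to-\infty$. We have $\int_{I_j}\Delta\le m_j/16$, and \eqref{block1} follows.

Call $j$ full if $\int_{I_j}\Delta=m_j/16$. If $j$ is not full, then $b_{j+1}=a_j$ and $m_{j+1}\ge2m_j$. Since ranks are at most $n$, each string of indices that are not full is followed by a full index, whose rank exceeds their total rank. Thus
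\[
\sum_jm_j\le2\sum_{j\text{ full}}m_j\le32\int\Delta\le64L.
\]
In particular the process stops. The intervals cover the support of $m$, and $m\le\min\{2m_j,n\}$ on $(a_j,b_j]$. Now \eqref{rank} completes the proof of \eqref{block2}.
\end{proof}

Our last lemma takes the place of Weyl differencing. Call $A\subset\T$ \emph{$K$-regular} if it is open, symmetric, contains $0$, and satisfies $|16A|\le K|A|$. We always assume $K\ge2$. For such a set, let
\[
\psi=\frac{1_A*1_A}{\|1_A*1_A\|_2},
\]
and note that $\widehat\psi\in\ell^1(G)$. Let $x_\theta$ have density $|U_\theta\psi|^2$, and let $z$ be uniform on $A$ and independent of $x_\theta$.

\begin{lemma}\label{weyl}
If $A$ is $K$-regular and $\|1_AU_\theta1_A\|>\eta>0$, then
\[
D(x_\theta+z)\ge D(z)-8\log(K/\eta).
\]
\end{lemma}

\begin{proof}
Define a homomorphism $\Lambda:G\to\T$ by letting $\Lambda h$ be the map $\xi\mapsto2\theta(h\cdot\xi)$. For $g\in L^2(\T)$, consider the ambiguity function
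\[
\mathcal A_g(w,h)=\int g(y)\overline{g(y-w)}e(-hy)\,dy=\sum_\xi\widehat g(\xi+h)\overline{\widehat g(\xi)}e(\xi w)
\]
on $\T\times G$. The second expression shows that
\begin{equation}\label{shear}
|\mathcal A_{U_\theta g}(w,h)|=|\mathcal A_g(w+\Lambda h,h)|.
\end{equation}

Choose a unit vector $g$ supported in $A$ with $\int_A|U_\theta g|^2>\eta^2$, and put $V=|U_\theta g|^2*1_{2A}$. Then $V\ge\eta^2$ on $A$ and $\int V\le K|A|$. By \eqref{shear} with $w=0$, we have $\widehat V(h)=0$ unless $\Lambda h\in2A$.

Put $\phi=|\widehat{1_A}|/|A|$, and list the support of $\phi$ in decreasing order of $\phi$. Going through this list, select $\xi_1,\xi_2,\dots$ greedily, subject to $\Lambda(\xi_i-\xi_j)\notin2A$ for $i\neq j$. The selected characters are orthogonal in $L^2(V\,dy)$. Bessel's inequality for the function $1_A/V$ gives
\[
\sum_i\phi(\xi_i)^2\le\frac1{|A|^2}\int V\int_A\frac1V\le\frac K{\eta^2}.
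\]
By the greedy choice, each $\xi$ in the support of $\phi$ therefore has an index $i(\xi)$ such that
\begin{equation}\label{index}
\Lambda\xi\in\Lambda\xi_{i(\xi)}+2A,\qquad i(\xi)\le K\eta^{-2}\phi(\xi)^{-2}.
\end{equation}
Now let $\xi$ be random with law $|\widehat\psi|^2=\phi^4/\sum\phi^4$. We have $\sum\phi^2=1/|A|$, and $\sum\phi^4\ge1/|2A|$ by Cauchy--Schwarz. Hence $\E\,i(\xi)\le K^2\eta^{-2}$. Comparison with a geometric distribution gives
\[
\mathbf H(i(\xi))\le1+\log\E\,i(\xi)\le1+2\log(K/\eta).
\]

By Plancherel, $|\mathcal A_\psi|^2$ is the density of a random pair $(w,h)$. Here $w\in4A$, and $h$ has the law of $\xi-\xi'$, where $\xi'$ is an independent copy of $\xi$. Couple the variables so that $h=\xi-\xi'$, and take $z$ independent of them all. By \eqref{shear} and Plancherel, $w-\Lambda h$ has the law of $x_\theta-x_\theta'$, where $x_\theta'$ is an independent copy of $x_\theta$. By \eqref{index},
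\[
w-\Lambda h+z\in\Lambda(\xi_{i(\xi')}-\xi_{i(\xi)})+9A.
\]
Lemma \ref{fisher} and \eqref{cover} now yield
\[
D(x_\theta+z)\ge D(x_\theta-x'_\theta+z)\ge-\log(K|A|)-2-4\log(K/\eta).
\]
This proves the lemma, since $D(z)=-\log|A|$, $\eta<1$ and $2\le3\log K$.
\end{proof}

\section{Proof of the main theorems}

Let $G$ be generated by a nonempty finite set $X\subset S^{n-1}$. Let $P$ be the orthogonal projection of $L^2(\T)$ onto the functions with spectrum in $G\cap S^{n-1}$. Both theorems will follow from the next estimate.

\begin{proposition}\label{main-prop}
If $n\ge12000$ and $A\subset\T$ is $K$-regular, then
\[
\|1_AP1_A\|\le2K^{6000/n}|A|^{2/n}.
\]
\end{proposition}

\begin{proof}[Proposition \ref{main-prop} implies Theorems \ref{main} and \ref{Lp}]
Let $N=\#X$ and $2<q\le3$. Define
\[
M=\sup\kappa^q\,|\{|f|>\kappa N\}|,
\]
where the supremum is over $0<\kappa<1$ and all $f=\sum_{\xi\in X}a_\xi e(\xi x)$ with $|a_\xi|\le1$. We claim that
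\begin{equation}\label{weak}
M\le16N^{-\frac n{n-2}}\qquad\text{when }n\ge C(q-2)^{-2}.
\end{equation}

\medskip

\noindent{\bf Step 1: a structured piece of a level set.}

Choose $f$ and $\kappa$ so that $\Omega=\{|f|>\kappa N\}$ has measure $\delta$ with $\kappa^q\delta\ge M/2$. Put $B=2/\kappa$ and $\Phi(x)=N^{-1}\sum_{\xi\in X}e(\xi x)$. The definition of $M$ gives
\begin{equation}\label{fourth}
\|\Phi\|_4^4\le4M\int_0^1u^{3-q}\,du\le4M\le8\delta.
\end{equation}
Let $T$ be convolution with $\Phi$. Then $NT$ is the projection onto the frequencies in $X$, so $0\le NT\le P$. For measurable $Y\subset\Omega$, put $u=1_Yf/|f|$. Then $\kappa N|Y|\le\langle f,u\rangle\le N\langle Tu,u\rangle^{1/2}$, that is,
\begin{equation}\label{TT}
\langle Tu,u\rangle\ge\kappa^2|Y|^2.
\end{equation}

In particular, the largest eigenvalue $\lambda$ of $1_\Omega T1_\Omega$ is at least $\kappa^2\delta$. Let $g$ be a corresponding unit eigenfunction. It is continuous on $\Omega$, and $|g|\le\|g\|_1/\lambda\le\kappa^{-2}\delta^{-1/2}$. The open set
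\[
Y=\{x\in\Omega:|g(x)|>\tfrac12\delta^{-1/2}\}
\]
carries at least $3/4$ of $\int|g|^2$, so $|Y|\ge\kappa^4\delta/2$. By \eqref{TT} and Cauchy--Schwarz,
\[
\kappa^4|Y|^2\le\iint_{Y\times Y}|\Phi(x-x')|^2\le\|\Phi\|_4^2\,\|1_Y*1_Y\|_2.
\]
With \eqref{fourth}, this gives $\|1_Y*1_Y\|_2^2\ge B^{-12}|Y|^3$. Take $H$ and $x_0$ from Theorem \ref{BSG}, and let $Y_0=Y\cap(x_0+H)$. Then $2H$ is covered by $B^C$ translates of $H$, and
\[
|H|\le B^C\delta,\qquad\beta:=\|1_{Y_0}g\|_2\ge B^{-C}.
\]

\medskip

\noindent{\bf Step 2: enlarging the piece.}

Restricting to $Y_0$ would lose a fixed power of $B$, so we enlarge it. Let $\mu$ be the probability measure with density $|\Phi|^4/\|\Phi\|_4^4$, and set
\[
\gamma=\tfrac18(\kappa^2\beta/2)^4,\qquad w_i=1_{Y_0}*\mu^{*i},\qquad Y_i=\{x\in\Omega:w_i(x)\ge\gamma^i\}.
\]
If $x\in\Omega\setminus Y_{i+1}$, then $\gamma^i\mu(x-Y_i)\le w_{i+1}(x)<\gamma^{i+1}$. So $\int_{Y_i}|\Phi(x-x')|^4dx'\le8\gamma\delta$. Estimating the Hilbert--Schmidt norm by Cauchy--Schwarz, we find
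\[
\|1_{Y_i}T1_{\Omega\setminus Y_{i+1}}\|\le(8\gamma)^{1/4}\delta\le\lambda\beta/2.
\]
With $g_i=\|1_{Y_i}g\|_2$, the eigenvalue equation gives
\[
\lambda g_i\le\|1_{Y_i}T1_{Y_{i+1}}\|\,g_{i+1}+\lambda\beta/2.
\]
Let $\ell=\lceil\sqrt n\rceil$. Since $g_0=\beta$ and $g_\ell\le1$, there is a first $i<\ell$ with $g_{i+1}\le\beta^{-1/\ell}g_i$. For this index $g_i\ge\beta$, and therefore
\begin{equation}\label{lower}
\|1_{Y_i}T1_{Y_{i+1}}\|\ge\tfrac12\beta^{1/\ell}\kappa^2\delta.
\end{equation}

Every $x\in Y_j$ satisfies $\mu^{*j}(x-Y_0)\ge\gamma^j$. A maximal disjoint family of such sets $x-Y_0$ has at most $\gamma^{-j}$ members. Hence $Y_j$ is covered by $\gamma^{-j}$ translates of $Y_0-Y_0\subset2H$. We conclude that
\[
Y_i\cup Y_{i+1}\subset A:=F+2H
\]
for a symmetric set $F$ with $0\in F$ and $\#F\le B^{C\ell}$. Since $|16A|\le(\#F)^{16}|32H|\le B^{C\ell}|H|$, the set $A$ is $B^{C\ell}$-regular and $|A|\le B^{C\ell}\delta$.

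\medskip

\noindent{\bf Step 3: the moment estimates.}

By \eqref{lower} and Proposition \ref{main-prop},
\[
\tfrac12B^{-C/\ell}\kappa^2\delta N\le\|1_AP1_A\|\le2B^{C\ell/n}\delta^{2/n}.
\]
Rearranging gives $\delta\le B^{2+C/\sqrt n}N^{-n/(n-2)}$. If $n\ge C(q-2)^{-2}$, the exponent of $B$ is at most $q$. Then $M\le2\kappa^q\delta\le2^{q+1}N^{-n/(n-2)}$, which proves \eqref{weak}.

Take $q=3$. By \eqref{fourth} and \eqref{weak},
\[
E(X)=N^4\|\Phi\|_4^4\le64N^{4-\frac n{n-2}},
\]
which is Theorem \ref{main}.

For Theorem \ref{Lp}, take $q=\min\{3,1+p/2\}$. Integrating \eqref{weak} gives $\|f\|_p\ll_pN^{\alpha+1/2}\|a\|_{\ell^\infty}$, where $\alpha=\frac12-\frac n{(n-2)p}$. For $C_0$ large we have $\alpha\ge\frac{p-2}{4p}$. Given arbitrary coefficients, order them by decreasing modulus. Those in positions $2^j,\dots,2^{j+1}-1$ have modulus at most $2^{-j/2}\|a\|_{\ell^2}$. By the bound just proved, applied to this subset of $X$, they contribute $O_p(2^{j\alpha}\|a\|_{\ell^2})$ to the norm. Summing over $2^j\le N$ proves \eqref{Lp-esti}.
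\end{proof}

It remains to establish the proposition.

\begin{proof}[Proof of Proposition \ref{main-prop}]
Since $1\in\Gamma$, orthogonality of characters gives
\[
P=\int_{\widehat\Gamma}e(-\theta(1))\,U_\theta\,d\theta.
\]
Consequently
\begin{equation}\label{layer}
\|1_AP1_A\|\le\int_0^1|\Theta_\eta|\,d\eta,\qquad\Theta_\eta=\{\theta:\|1_AU_\theta1_A\|>\eta\}.
\end{equation}
The sets $\Theta_\eta$ are open. Fix $\eta>0$ for which $\Theta=\Theta_\eta$ is nonempty, and put $L=8\log(K/\eta)$.

\medskip

\noindent{\bf Step 1: excluded time differences.}

Let $z$ and $x_\theta$ be as in Lemma \ref{weyl}. A sum of $16$ copies of $z$ lies in $16A$, so \eqref{cover} shows that Lemma \ref{blocks} applies. Take $I_j$, $\Pi_j$ and $m_j$ from that lemma. They do not depend on $\theta$. Define
\[
d_\theta(s)=\tr\big(J_z(s)-J_{x_\theta+z}(s)\big).
\]
The matrix inside the trace is nonnegative by Lemma \ref{fisher}. By \eqref{debruijn} and Lemma \ref{weyl}, $\int d_\theta\le L$ for every $\theta\in\Theta$. The positive integers
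\[
h_j(\theta)=1+\Big\lfloor\frac8{m_j}\int_{I_j}d_\theta\Big\rfloor
\]
depend measurably on $\theta$. By \eqref{block2}, they satisfy
\begin{equation}\label{budget}
\sum_jm_jh_j(\theta)\le72L\qquad(\theta\in\Theta).
\end{equation}

We claim that, if $t\ne0$ is real and $h_j(\theta)=h_j(\theta+t)=h$, then
\begin{equation}\label{exclude}
\sigma:=\log\frac{|t|}{2\pi}\notin[2a_j+h,\,2b_j-h].
\end{equation}
Indeed, suppose that $s$ and $\sigma-s$ both lie in $I_j$. Lemma \ref{uncertainty}, applied to $U_\theta\psi$, and Lemma \ref{fisher} give
\[
J_{x_\theta+z}(s)+J_{x_{\theta+t}+z}(\sigma-s)\le\Id.
\]
Take the trace against $\Pi_j$ and use \eqref{block1}. We obtain
\[
d_\theta(s)+d_{\theta+t}(\sigma-s)\ge\tfrac58m_j+\tfrac58m_j-m_j=\tfrac14m_j.
\]
If \eqref{exclude} fails, the admissible $s$ form an interval of length at least $h$. Then $\int_{I_j}(d_\theta+d_{\theta+t})\ge hm_j/4$. This is impossible, because each of the two integrals is less than $hm_j/8$.

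\medskip

\noindent{\bf Step 2: packing.}

Let $\mathcal J$ be any set of indices. For a vector $\mathbf h=(h_j)_{j\in\mathcal J}$ of positive integers, let $\Theta(\mathbf h)$ consist of those $\theta\in\Theta$ with $h_j(\theta)=h_j$ for all $j\in\mathcal J$. Put
\[
u_j=2\pi e^{2a_j+h_j},\qquad v_j=2\pi e^{2b_j-h_j}.
\]
For each $j\in\mathcal J$ with $v_j\ge4u_j$, let $F_j=2u_j\Z\cap[0,v_j/2]$. It has at least $v_j/(4u_j)$ elements. If $j<j'$ are two such indices, then $v_{j'}\le e^{-2}u_j$. So the diameters of all the $F_{j'}$ with $j'>j$ add up to at most $u_j$.

Consider two different tuples in $\prod_jF_j$, and let $j$ be the first index at which they differ. Their sums differ by a real number whose absolute value lies in $[u_j,v_j]$. By \eqref{exclude}, the translates of $\Theta(\mathbf h)$ by these two sums are disjoint. Hence
\begin{equation}\label{pack}
|\Theta(\mathbf h)|\le\prod_{j\in\mathcal J}\frac{4u_j}{v_j}=\prod_{j\in\mathcal J}4e^{2h_j-2|I_j|}.
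\end{equation}
The indices with $v_j<4u_j$ may be included here, as their factors exceed $1$.

\medskip

\noindent{\bf Step 3: summing over the intervals.}

Since $4e^{-3h}\le2^{-h}$ for $h\ge1$, \eqref{pack} implies
\[
\int_\Theta\exp\Big(\sum_{j\in\mathcal J}\big(2|I_j|-5h_j(\theta)\big)\Big)\,d\theta\le\sum_{\mathbf h}\prod_{j\in\mathcal J}2^{-h_j}=1.
\]
Let $\bar h_j$ be the average of $h_j$ over $\Theta$. By Jensen's inequality,
\[
-\log|\Theta|\ge\sum_{j\in\mathcal J}(2|I_j|-5\bar h_j).
\]
Choose $\mathcal J$ to be the set of indices whose terms are positive. The right side then dominates the sum over all $j$ with any weights in $[0,1]$. Take the weights $\min\{2m_j,n\}/n$. By \eqref{block2} and \eqref{budget},
\[
-\log|\Theta|\ge\frac2n\big(D(z)-8L\big)-\frac{10}n\sum_jm_j\bar h_j\ge\frac2nD(z)-\frac{736}nL.
\]
Recalling that $D(z)=-\log|A|$ and $L=8\log(K/\eta)$, we arrive at
\[
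|\Theta_\eta|\le(K/\eta)^{6000/n}|A|^{2/n}.
\]
For $n\ge12000$ we have $\int_0^1\eta^{-6000/n}d\eta\le2$, and the proposition follows from \eqref{layer}.
\end{proof}

\end{document}
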